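\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Sheaves on divisors and the Denef-Moore formula]{A sharp
Bogomolov-Gieseker type inequality on divisors and the Denef-Moore formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\tT}{\mathcal{T}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Coh}{Coh}

\begin{document}

\begin{abstract}
We prove a sharp upper bound for the third Chern character of a
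semistable two dimensional sheaf on any smooth projective 3-fold.
The support may be singular, reducible and non-reduced.
We then study Toda's conjecture on Denef-Moore's formula for
Calabi-Yau 3-folds of arbitrary Picard number.
We prove the conjectured formula unconditionally, and we prove the
conjectured vanishing of D4-brane invariants in the class $mH$ for
$m\ge 12$, or for $m\ge 3$ if $H$ is base point free.
\end{abstract}

\maketitle

\section{Introduction}

Donaldson-Thomas (DT) invariants of two dimensional sheaves on a
Calabi-Yau 3-fold $X$ are the indices of D4-brane black holes.
In their work on the conjecture of Ooguri-Strominger-Vafa~\cite{OSV},
Denef-Moore~\cite{DM} argued that the generating series of these
indices starts with the structure sheaf of a divisor, and that its
first terms are products of two curve counting invariants.
Toda~\cite{Toda} turned both assertions into a precise conjecture.
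He derived it, for $\Pic(X)=\mathbb{Z}$, from the Bogomolov-Gieseker
type inequality proposed in~\cite{BMT}. He left open a direct proof of
the first assertion for singular supports, and the case of higher
Picard number. (cf.~\cite[Remarks~3.4, 3.20]{Toda}.)
In higher Picard number the inequality of~\cite{BMT} is now known to be
false, even for Calabi-Yau 3-folds~\cite{Sch}, \cite{MS}.

This paper has two aims:
\begin{itemize}
\item We prove a sharp bound for $\ch_3$ of semistable two dimensional
sheaves on an arbitrary smooth projective 3-fold. The proof does not
use stability conditions on the derived category.
\item We prove Toda's conjecture in arbitrary Picard number, except for
its vanishing statement in degrees $m\le 11$.
\end{itemize}

\subsection{Donaldson-Thomas invariants}
A Calabi-Yau 3-fold is a smooth projective 3-fold $X$ over $\mathbb{C}$
with $K_X\cong\oO_X$ and $H^1(\oO_X)=0$. We fix an ample divisor $H$,
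and take Chern characters and curve classes in rational cohomology. For
\begin{align}\label{v}
v=(0,mH,-\beta,-n), \quad m\in\mathbb{Z}_{>0},
\end{align}
let $\DT_H(v)\in\mathbb{Q}$ be the invariant of~\cite{JS} which counts
$H$-Gieseker semistable sheaves of Chern character $v$. We set
\begin{align*}
N(v)=n+\frac{(\beta\cdot H)^2}{2mH^3}+\frac{H^3}{24}m^3 .
\end{align*}
This number is zero for the structure sheaf of a member of
$\lvert mH\rvert$. We write $I_{n,\beta}$ and $P_{n,\beta}$ for the
invariants counting ideal sheaves of curves and
Pandharipande-Thomas stable pairs, with curve class $\beta$ and Euler
characteristic $n$.

\subsection{Toda's conjecture}
By a \textit{splitting} of $v$ we mean a choice of $D_i\in\Pic(X)$,
curve classes $\beta_i$ and $n_i\in\mathbb{Z}$, for $i=1,2$, such that
$v=v_1+v_2$, where
\begin{align}\label{v12}
v_1=-e^{D_1}(1,0,-\beta_1,n_1), \quad v_2=e^{D_2}(1,0,-\beta_2,-n_2),
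\end{align}
and $P_{n_1,\beta_1}I_{n_2,\beta_2}\neq 0$. Its Euler pairing is
\begin{align*}
\chi(v_2,v_1)=\chi(\oO_X(mH))-mH\cdot(\beta_1+\beta_2)-n_1-n_2 .
\end{align*}
Written coefficient by coefficient, the conjecture is as follows.

\begin{conj}{\bf \cite[Conjecture~1.1]{Toda}}\label{conj}

(i) If $N(v)<0$, then $\DT_H(v)=0$.

(ii) For every $\xi\ge 1$ there are $\mu,\delta>0$ and $m(\xi,\mu)$
with the following property. If $m>m(\xi,\mu)$ and
$N(v)<\mu H^3m^{3-\xi}/24$, then
\begin{align}\label{DM}
\DT_H(v)=\sum(-1)^{\chi(v_2,v_1)-1}\chi(v_2,v_1)
P_{n_1,\beta_1}I_{n_2,\beta_2},
\end{align}
where the sum runs over the splittings of $v$ with
\begin{align}\label{cutoff}
\beta_i\cdot H<\delta m^{2-\xi}, \quad
\lvert n_i\rvert<\delta m^{3-\xi}, \quad i=1,2.
\end{align}
\end{conj}

\subsection{Main results}
Let $(X,H)$ be any polarized smooth projective 3-fold over
$\mathbb{C}$. For a prime divisor $S\subset X$ with normalization
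$\nu\colon S^{\nu}\to X$, let $N_S^{\vee}\subset\nu^{\ast}\Omega_X$ be
the saturated rank one subsheaf which is generically the conormal
bundle of $S$. We define the \textit{conormal slope} of $S$ by
\begin{align*}
\lambda(S)=\frac{c_1(N_S^{\vee})\cdot\nu^{\ast}H}{H^2\cdot S}.
\end{align*}
For a pure two dimensional sheaf $E$, let $\lambda(E)$ be the maximum of
$\lambda(S)$ over the irreducible components of its support.
We write $\ch^B=e^{-B}\ch$.

\begin{thm}\label{thm:BG}
Let $B\in\NS(X)_{\mathbb{Q}}$, and let $E$ be a pure two dimensional
sheaf on $X$ which is $B$-twisted $H$-slope semistable with
$H\cdot\ch_2^B(E)=0$. Set $M=H^2\cdot\ch_1(E)$. Then
\begin{align}\label{BG}
\ch_3^B(E)\le\frac{M}{24}
\left(\max\left\{\frac{M}{H^3},\ \lambda(E)\right\}\right)^2 .
\end{align}
If $X$ is Calabi-Yau, then $\lambda(E)\le 12$. If moreover $H$ is base
point free, then $\lambda(E)\le 3$.
\end{thm}

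The condition $H\cdot\ch_2^B(E)=0$ can always be arranged by adding a
multiple of $H$ to $B$. Equality occurs in (\ref{BG}) for each of the
two terms of the maximum. The term $\lambda(E)$ cannot be dropped, even
when $\ch_1(E)=H$. (cf.~Section~\ref{sec:app}.)

Since $B$ and $H$ are arbitrary, the theorem also covers the twisted
stability used in the study of modularity of D4-brane indices.

\begin{cor}\label{cor:polar}
Let $X$ be a Calabi-Yau 3-fold, $A$ a base point free ample divisor, and
$D$ a divisor such that $D-3A$ is nef. Let $E$ be a $B$-twisted
$D$-slope semistable two dimensional sheaf with $\ch_1(E)=D$ and
$D\cdot\ch_2^B(E)=0$. Then $\ch_3^B(E)\le D^3/24$.
\end{cor}

For the twist $B$ with $\ch_2^B(E)=0$, this is the bound
$\hat{q}_0\le(D^3+c_2(X)\cdot D)/24$ on polar terms in the physics
literature~\cite{DM}, \cite{AGMP}. Our second result is the following.

\begin{thm}\label{thm:DM}
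Let $(X,H)$ be a polarized Calabi-Yau 3-fold of any Picard number.

(i) Conjecture~\ref{conj} (i) holds for $m\ge 12$. If $H$ is base point
free, it holds for $m\ge 3$.

(ii) Conjecture~\ref{conj} (ii) holds. There is $\mu_0=\mu_0(X,H)>0$ such
that one can take any $\mu\in(0,\mu_0]$, together with
$\delta=\mu H^3/2$ and $m(\xi,\mu)=100\mu^{-2}$.
\end{thm}

We are not able to prove Conjecture~\ref{conj} (i) for the remaining
values of $m$. Remark~\ref{rmk:small} describes the supports that a
counterexample must have.

Let us compare these results with earlier ones.
Assuming the inequality of~\cite{BMT}, Feyzbakhsh~\cite{Fey} proved a
modification of Conjecture~\ref{conj} in arbitrary Picard number.
Li-Liu-Perry-Zhao~\cite{LLPZ} proved that inequality on every 3-fold up
to an error term; see also~\cite{CF}, \cite{Rek}. Their error term has
size $O(m)$ for the class (\ref{v}), so it does not give the exact bound
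$N(v)\ge 0$. The preprint~\cite{OAI} removes the error term above a
threshold depending on $(X,H)$ and on the twist. This implies
Conjecture~\ref{conj} (i) for $m$ larger than a constant depending on
$(X,H)$. In Theorem~\ref{thm:BG} the threshold is explicit, and for
Calabi-Yau 3-folds it is independent of $X$, $H$ and $B$.
For a split thickening of a smooth ample surface, a direct proof of the
bound was given in~\cite[Theorem~4.3]{Toda}.

Our proof of Theorem~\ref{thm:DM} (ii) follows the wall-crossing method
of~\cite{Toda} and~\cite{Fey}, with~\cite{LLPZ} in place of the
conjectural inequality. The additional step is Lemma~\ref{lem:small},
which recovers the exact cut off (\ref{cutoff}) in spite of the error
term.

\subsection{Outline of the proof of Theorem~\ref{thm:BG}}
We restrict $E$ to a surface $T$ of large degree, reduce modulo $p$, and
pull back by the Frobenius morphism. Let $G$ be the resulting one
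dimensional sheaf, suitably twisted. Up to lower order terms,
$p^3\ch_3^B(E)$ is bounded by a sum of cohomology groups of twists
of $G$. A Clifford type inequality bounds this sum by two
contributions. One comes from the multiplicities of the
Harder-Narasimhan factors of $G$, and the other from the variance of
their slopes.

The use of Frobenius pull-backs and of their canonical connection is
classical~\cite{Gie}, \cite{SB}, \cite{Lan}, and it is also the method
of~\cite{LLPZ}. The difficulty for torsion sheaves is that $G$ can have
about $p$ Harder-Narasimhan factors, so its instability survives in the
limit $p\to\infty$. We show that every step of the filtration is close
to a subsheaf preserved by logarithmic vector fields. Such a subsheaf is
described by a chain of $p$ subsheaves of $E|_T$. Averaging the
semistability inequalities over this chain gives the sharp bound for the
variance.

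\subsection{Plan of the paper}
Section~\ref{sec:back} collects the background. We prove
Theorem~\ref{thm:BG} in Section~\ref{sec:BG}, and
Corollary~\ref{cor:polar} and Theorem~\ref{thm:DM} in
Section~\ref{sec:DM}. Section~\ref{sec:app} contains examples.

\section{Background}\label{sec:back}

\subsection{Twisted slope stability}
For a two dimensional sheaf $E$ on $X$, we set $M(E)=H^2\cdot\ch_1(E)$.
Its $B$-twisted slope is $H\cdot\ch_2^B(E)/M(E)$. A pure sheaf $E$ is
\textit{slope semistable} if no non-zero subsheaf has bigger slope. It is
\textit{slope stable} if every subsheaf $E'$ with $0<M(E')<M(E)$ has
smaller slope. Adding a multiple of $H$ to $B$ does not change these
notions. A slope semistable sheaf has a filtration whose factors are
slope stable of the same slope. A Gieseker semistable sheaf is slope
semistable for $B=0$.

\subsection{Conormal slopes}
The following lemma proves the last two sentences of
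Theorem~\ref{thm:BG}.

\begin{lem}\label{lem:conormal}
Let $A$ be a base point free ample divisor on $X$. For every prime
divisor $S$, we have
\begin{align*}
\lambda(S)\le\frac{(K_X+3A)\cdot H\cdot S}{H^2\cdot S}.
\end{align*}
In particular $\lambda(S)\le 12$ if $X$ is Calabi-Yau.
\end{lem}
\begin{proof}
Three general sections of $\oO_X(A)$ define a rational map to
$\mathbb{P}^2$ which is a finite morphism on $S$. The generator of
$\Omega^2_{\mathbb{P}^2}(3)$ pulls back to a section of
$\Omega_X^2(3A)\cong\tT_X(K_X+3A)$, where $\tT_X$ is the tangent bundle.
This twisted 2-form is non-zero on the smooth locus of $S$, so the
corresponding vector field is generically transverse to $S$.
It gives a non-zero map $N_S^{\vee}\to\nu^{\ast}\oO_X(K_X+3A)$, and the
inequality follows. If $X$ is Calabi-Yau, we can take $A=4H$, since
$K_X+4H$ is base point free by~\cite{EL}.
\end{proof}

\subsection{Tilt stability}\label{subsec:tilt}
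The rest of this section is used only in Section~\ref{sec:DM}, and $X$
is Calabi-Yau. We set $\kappa=H^3$. For $\alpha>0$ and
$b\in\mathbb{R}$, tilt stability~\cite{BMT}, \cite{BMS} is defined on the
tilt of $\Coh(X)$ at the slope $b$ by the function
\begin{align*}
\nu_{\alpha,b}=\frac{H\cdot\ch_2^{bH}-\alpha^2\kappa\ch_0/2}{M_b},
\quad M_b=H^2\cdot\ch_1^{bH},
\end{align*}
whose value is $\infty$ if $M_b=0$. The discriminant
$\Delta=M_b^2-2\kappa\ch_0\,H\cdot\ch_2^{bH}$ does not depend on $b$, and
it is non-negative for semistable objects. Hence a semistable object of
rank $r$ with $\nu_{\alpha,b}=0$ satisfies
\begin{align}\label{mass}
M_b=\sqrt{\Delta+\alpha^2\kappa^2r^2}\ge\alpha\kappa\lvert r\rvert,
\quad\text{and}\quad M_b\in\mathbb{Z}_{\ge 1}\text{ if }r=0.
\end{align}
We use the following special case of~\cite[Theorem~1.1]{LLPZ}.

\begin{thm}[Li-Liu-Perry-Zhao]\label{thm:LLPZ}
There is a constant $C=C(X,H)>0$ such that every
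$\nu_{\alpha,b}$-semistable object with $\nu_{\alpha,b}=0$ satisfies
\begin{align*}
\ch_3^{bH}\le\frac{\alpha^2}{6}M_b+C\sqrt{\Delta}.
\end{align*}
\end{thm}

For a class $w$, the conditions $\nu_{\alpha,b}(w)=0$ and $M_b(w)>0$
define a curve parameterized by $\alpha$. It is a vertical ray if $w$ has
rank zero. A \textit{decomposition} of $w$ at a point of this curve is
an expression of $w$ as a sum of at least two classes of semistable
objects with $\nu_{\alpha,b}=0$. Along the curve, the set of semistable
objects of class $w$ changes only at a discrete set of walls. At each
wall $w$ has a decomposition with some summand of non-zero rank.

There is no wall for $\alpha\gg 0$, and the semistable objects there are
as follows. (cf.~\cite[Section~7.2]{BMT}, \cite[Section~3]{FT1},
\cite{Fey}.)
\begin{itemize}
\item In rank $0$, they are the slope semistable two dimensional sheaves.
\item In rank $1$, they are the sheaves $I_Z\otimes\oO_X(D)$ with
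$\dim Z\le 1$.
\item In rank $-1$, they are the objects
$(\oO_X\to F)^{\vee}\otimes\oO_X(D)[1]$, where $(\oO_X\to F)$ is a
stable pair and $\vee$ is the derived dual.
\end{itemize}

\subsection{Wall-crossing of DT type invariants}\label{subsec:JS}
By~\cite[Section~4]{FT0}, there are invariants $J_{\alpha,b}(w)$ counting
tilt semistable objects of finite slope, and they obey the wall-crossing
formula of~\cite{JS}. We need only its simplest case. Suppose that $v$
has rank zero, and that every decomposition of $v$ at $(\alpha,b)$ has the
form $v=v_1+v_2$, with $v_1$ of rank $-1$ and $v_2$ of rank $1$. Then
for $0<\varepsilon\ll 1$,
\begin{align}\label{JS}
&J_{\alpha+\varepsilon,b}(v)-J_{\alpha-\varepsilon,b}(v)\\
\notag
&\qquad=\sum(-1)^{\chi(v_2,v_1)-1}\chi(v_2,v_1)
J_{\alpha,b}(v_1)J_{\alpha,b}(v_2),
\end{align}
where the sum runs over these decompositions.

\section{Proof of Theorem~\ref{thm:BG}}\label{sec:BG}

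The inequality (\ref{BG}) is unchanged when $H$ is replaced by a
multiple, so we assume that $H$ is very ample. It is enough to prove
\begin{align}\label{goal}
\ch_3^B(E)\le\frac{\lambda^2M}{24}
\quad\text{for every}\quad
\lambda\ge\max\left\{\frac{M}{H^3},\lambda(E)\right\}.
\end{align}
For fixed $\lambda$, both sides of (\ref{goal}) are additive, and the
condition on $\lambda$ passes to the stable factors of $E$. So we assume
that $E$ is slope stable, and we fix such a $\lambda$. Note that
$\lambda>0$.

\subsection{Restriction to a surface}
Let $Z$ be the scheme theoretic support of $E$, and let $S_i$ be its
reduced irreducible components. Three general sections of $\oO_X(H)$
define a rational map $\pi\colon X\dashrightarrow\mathbb{P}^2$.
Its base locus is finite and disjoint from $Z$, and $\pi|_Z$ is finite.
At a given point, failure to be a submersion is a condition of
codimension two on the sections. Hence $\pi$ is a submersion at all but
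finitely many points of $Z$.

Let $Y\subset\mathbb{P}^2$ be a general curve of large degree $k$, and
let $T\in\lvert kH\rvert$ be its pull-back. By Bertini's theorem, $T$ is
integral and smooth away from the base points, and each
$\Gamma_i=S_i\cap T$ is an integral curve. We set
$\Gamma=\bigcup\Gamma_i$. The sheaf $E_T=E|_T$ is pure of dimension one.
All one dimensional sheaves below are supported on $\Gamma$, which lies
in the smooth locus of $T$. Their Chern characters, the Riemann-Roch
formula and Serre duality are understood on a resolution of $T$.

The next lemma is a twisted form of the restriction theorem for pure
sheaves~\cite{Pav}. The proof combines arguments of Langer~\cite{Lan} and
Simpson~\cite{Sim}.

\begin{lem}\label{lem:restrict}
If $k\gg 0$, every subsheaf $E'\subset E_T$ satisfies $\ch_2^B(E')\le 0$
on $T$. Also $\ch_2^B(E_T)=0$.
\end{lem}
\begin{proof}
The last claim is clear. In this proof, implied constants do not depend
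on $k$. The sheaf $V=\pi_{\ast}E$ is torsion free of rank $M$, and it is
a module over $\aA=\pi_{\ast}\oO_Z$. Suppose that $E'\subset E_T$ is
saturated and $\ch_2^B(E')>0$. Let $r$ be the rank of
$V'=\pi_{\ast}E'\subset V|_Y$, so that $0<r<M$. Riemann-Roch on $T$ and
on $Y$ gives $\ch_2^B(E')=\deg V'+O(k)$. Hence the kernel $W$ of
$V\to(V|_Y)/V'$ satisfies
\begin{align*}
c_1(W)=-(M-r)k+O(1), \quad 2\ch_2(W)\ge(M-r)k^2-O(k).
\end{align*}
Let $r_j$ and $\mu_j$ be the ranks and slopes of the Harder-Narasimhan
factors of $W$. Since $V(-k)\subset W\subset V$, we have
$-k-c\le\mu_j\le c$ for a constant $c$. Bogomolov's inequality gives
$\sum r_j\mu_j^2\ge 2\ch_2(W)$, so
\begin{align*}
\sum_j r_j(c-\mu_j)(\mu_j+k+c)\le O(k).
\end{align*}
Every term is non-negative. Thus each $\mu_j$ is $O(1)$ or $-k+O(1)$.
By the value of $c_1(W)$, the factors of the first kind form a subsheaf
$W_1\subset W$ of rank $r$.

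Let $V_1$ be the saturation of $W_1$ in $V$. Both have degree $O(1)$, so
they agree at the generic point of $Y$. Hence $V_1|_Y=V'$ generically.
As $V'$ is an $\aA$-submodule, the map
$\aA\otimes V_1\to(V/V_1)^{\vee\vee}$ vanishes along $Y$. The
Harder-Narasimhan slopes of $V_1$ and $V/V_1$ are $O(1)$, so this map is
zero for $k\gg 0$. Therefore $V_1=\pi_{\ast}E_1$ for a saturated subsheaf
$E_1\subset E$, and $E'$ is the saturation of $E_1|_T$.

The length of $E'/(E_1|_T)$ is at most that of
$(V/V_1)^{\vee\vee}/(V/V_1)$. The latter is $O(1)$, since the quotients
$V/V_1$ form a bounded family by~\cite[Lemma~1.7.9]{HL}. So
\begin{align*}
\ch_2^B(E')\le kH\cdot\ch_2^B(E_1)+O(1).
\end{align*}
As $E$ is stable and $B$ is rational, $H\cdot\ch_2^B(E_1)$ is at most a
fixed negative number. This is a contradiction for $k\gg 0$.
\end{proof}

We now fix $k$ and $T$, and set
\begin{align*}
d=H^2\cdot T=kH^3, \quad e=H\cdot\ch_1(E_T)=kM.
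\end{align*}
Let $\tT$ be the tangent sheaf of $T$, and let $\tT_{\log}\subset\tT$
consist of the derivations which preserve the ideal of the reduced curve
$\Gamma$. The quotient $\tT/\tT_{\log}$ is a torsion free
$\oO_{\Gamma}$-module of rank one.

\begin{lem}\label{lem:N}
There is a line bundle $\nN\subset\tT/\tT_{\log}$ on $\Gamma$ such that
$\deg\nN|_{\Gamma_i}\ge-\lambda\,H\cdot\Gamma_i$ for all $i$.
\end{lem}
\begin{proof}
Outside a finite set, $S_i^{\nu}$ is smooth and $N_{S_i}^{\vee}$ is a line
subbundle of $\nu^{\ast}\Omega_X$. At such a point $x$, it annihilates a
plane $\Pi_x$ in the tangent space of $X$. The preimage of $T$ in
$S_i^{\nu}$ avoids the finite set, and it is the normalization
$\Gamma_i^{\nu}$.

We claim that $\Pi_x$ is not the tangent plane of $T$ for any
$x\in\Gamma_i^{\nu}$. Otherwise $\ker d\pi\subset\Pi_x$, and
$d\pi(\Pi_x)$ is tangent to $Y$. The first condition confines $x$ to a
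proper closed subset of $S_i^{\nu}$, which is independent of $Y$. The
lines $d\pi(\Pi_x)$ then form a subset of the projectivized tangent
bundle of $\mathbb{P}^2$ of dimension at most one, and a general $Y$ is
tangent to none of them.

It follows that the pull-back of $\tT/\tT_{\log}$ to $\Gamma_i^{\nu}$,
modulo torsion, is dual to the restriction of $N_{S_i}^{\vee}$. Its
degree is $-\lambda(S_i)H\cdot\Gamma_i$. At each singular point of
$\Gamma$, a general germ of vector field generates this line bundle on
all the branches. We let $\nN$ be generated by this germ at the singular
point, and be equal to $\tT/\tT_{\log}$ on the smooth locus of $\Gamma$.
\end{proof}

\subsection{Reduction to positive characteristic}
Choose $q\in\mathbb{Z}_{>0}$ and a line bundle $\lL$ with $c_1(\lL)=qB$.
Choose $K\in\mathbb{Z}_{>0}$ such that $\tT(K)$ and $\tT_{\log}(K)$ are
globally generated. We spread out all the data over a finitely generated
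subring of $\mathbb{C}$. After localizing this ring, the properties
above hold on all geometric fibers. For Lemma~\ref{lem:restrict}, this is
the openness of twisted semistability, which follows from the properness
of Quot schemes as in~\cite[Proposition~2.3.1]{HL}.

From now on we work on a geometric fiber of large characteristic $p$, and
keep the same notation. \textit{All constants, explicit or implied, are
independent of the fiber.} Let $F$ be the absolute Frobenius morphism,
which is flat on $X$ and on the smooth locus of $T$. We set
\begin{align*}
L=\lL^{-\lfloor p/q\rfloor}, \quad G=F^{\ast}E_T\otimes L.
\end{align*}
Since $F^{\ast}$ multiplies $\ch_i$ by $p^i$, Riemann-Roch and
Lemma~\ref{lem:restrict} give
\begin{align}
\label{RR3}
\chi(F^{\ast}E\otimes L)&=p^3\ch_3^B(E)+O(p^2), \quad \chi(G)=O(p),\\
\label{RR2}
\chi(F^{\ast}E'\otimes L)&\le O(p)\quad\text{for all }E'\subset E_T.
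\end{align}
The constant in (\ref{RR2}) is independent of $E'$, because $\ch_1(E')$
takes only finitely many values.

For a pure one dimensional sheaf $Q$, we write $e(Q)=H\cdot\ch_1(Q)$ for
its multiplicity, and we call $\chi(Q)/e(Q)$ its \textit{slope}. In the
rest of this section, semistability refers to this slope. We write
$\mu_{\min}(Q)$ for the least slope of a non-zero pure quotient. We will
often use that $\mu_{\min}(Q')\ge\mu_{\min}(Q)$ if there is a generically
surjective map $Q\to Q'$. We also set
\begin{align*}
\Theta(Q)=\sum_{i\ge 0}h^0(Q(-ik))+\sum_{i\ge 1}h^1(Q(ik)).
\end{align*}
This is finite, and subadditive in exact sequences of pure sheaves. The
restriction sequences for $T\subset X$ show that
\begin{align}\label{Theta}
\chi(F^{\ast}E\otimes L)\le
h^0(F^{\ast}E\otimes L)+h^2(F^{\ast}E\otimes L)\le\Theta(G).
\end{align}

\subsection{A Clifford type inequality}
We first bound $\Theta$ for semistable sheaves. A general member
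$C\in\lvert\oO_T(1)\rvert$ is a smooth connected curve of degree $d$ and
of fixed genus $g$. The following is a growth estimate in the style of
Castelnuovo and of Cauchy-Davenport.

\begin{lem}\label{lem:growth}
There is a constant $c_0\ge 1$ with the following property. If $U$ is a
sheaf of finite length on $C$ and $W\subset H^0(U)$ is a subspace which
generates $U$, then for all $i\ge 0$,
\begin{align*}
\dim\left(H^0(\oO_T(i))\cdot W\right)\ge
\min\{h^0(U),\ \dim W+di-c_0\}.
\end{align*}
\end{lem}
\begin{proof}
The left side is at least $\dim W$. So after enlarging $c_0$ we may
assume that $di\ge 6g$ and that $H^0(\oO_T(i))\to H^0(\oO_C(i))$ is
surjective. Take a point $P\in C$ outside the support of $U$, and set
$R_l=H^0(\oO_C(lP))$. The spaces $R_lW$ increase with $l$, and their union
is $H^0(U)$.

Suppose that $R_{l+1}W=R_lW$ for some $l\ge 2g$. For each $r\ge 2g$,
there is $f\in R_r$ with a pole of order exactly $r$. Then
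$R_{l+r+1}=R_{l+r}+fR_{l+1}$, and hence $R_{l+r+1}W=R_{l+r}W$. It follows
that $R_{l+2g}W=H^0(U)$. Consequently, for every $l\ge 0$,
\begin{align*}
\dim R_lW\ge\min\{h^0(U),\ \dim W+l-4g\}.
\end{align*}
We take $l=di-2g$. The line bundle $\oO_C(i)(-lP)$ has degree $2g$, so it
has a section $\sigma$ which is invertible on the support of $U$. Since
$\sigma R_l\subset H^0(\oO_C(i))$, the lemma follows with $c_0\ge 6g$.
\end{proof}

\begin{lem}\label{lem:Clifford}
There is a constant $c_1$ with the following property. Let $Q$ be a
semistable sheaf of multiplicity $\epsilon$ and slope $a\le 0$. If
$h^0(Q)\neq 0$, then $2d\lvert a\rvert\le\epsilon+c_1$ and
\begin{align*}
h^0(Q)\le\frac{1}{2d}\left(\frac{\epsilon}{2}-d\lvert a\rvert\right)^2
+O(\epsilon).
\end{align*}
\end{lem}
\begin{proof}
For $j\le 0$, let $Q_j\subset Q$ be the subsheaf such that $Q_j(j)$ is
generated by $H^0(Q(j))$. We choose $C$ avoiding the associated points of
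the finitely many sheaves $Q$ and $Q/Q_j$. Then $Q_j|_C\subset Q|_C$. Set
\begin{align*}
w_j=h^0(Q(j))-h^0(Q(j-1)), \quad u_j=e(Q_j)-w_j.
\end{align*}
The image of $H^0(Q(j))$ in $H^0(Q(j)|_C)$ has dimension $w_j$ and
generates $Q_j(j)|_C$. In particular $u_j\ge 0$.

Suppose that $w_j>0$. We apply Lemma~\ref{lem:growth} to this image. For
$i\ge 1$ it gives
\begin{align*}
h^0(Q_j(j+i))-h^0(Q_j(j+i-1))\ge e(Q_j)-\max\{0,u_j+c_0-di\}.
\end{align*}
Summing over $i$, we obtain
$\chi(Q_j(j))\ge h^0(Q(j))-(u_j+c_0)^2/2d$. The semistability of $Q$ now
gives
\begin{align}\label{Cl1}
h^0(Q(j))\le\frac{(u_j+c_0)^2}{2d}+(a+j)(u_j+w_j).
\end{align}
Set $c_1=c_0^2+2c_0$. Since $(u+c_0)^2\le(u+1)(u+c_1)$ for $u\ge 0$,
the inequality (\ref{Cl1}) implies
\begin{align*}
u_j\ge 2d\lvert a+j\rvert-c_1.
\end{align*}
The case $j=0$ is the first assertion. Another application of
Lemma~\ref{lem:growth} gives
\begin{align*}
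w_0\ge w_j+\min\{u_j,\ d\lvert j\rvert-c_0\}\ge w_j+d\lvert j\rvert-c_1.
\end{align*}
Let $c_2=c_1+d$, $y=w_0+c_2$ and $\epsilon'=\epsilon+2c_2$. Summing over
$j\le 0$, we get
\begin{align}\label{Cl2}
h^0(Q)\le\frac{y^2}{2d}.
\end{align}
For $j=0$, the right side of (\ref{Cl1}) is a convex function of
$u_0\in[0,\epsilon-w_0]$. So either $h^0(Q)\le c_0^2/2d$, and we are
done, or
\begin{align}\label{Cl3}
h^0(Q)\le\frac{(\epsilon'-y)^2}{2d}+a\epsilon'+O(\epsilon).
\end{align}
Here we used $a=O(\epsilon)$. On the interval $0\le y\le\epsilon'$, the
bound (\ref{Cl2}) increases and the bound (\ref{Cl3}) decreases. Their
main terms agree at $y=\epsilon'/2-d\lvert a\rvert$, which lies in this
interval. Evaluating there proves the second assertion.
\end{proof}

\begin{prop}\label{prop:Theta}
If $Q$ is semistable of multiplicity $\epsilon$ and slope $a$, then
\begin{align*}
k\Theta(Q)\le\frac{\epsilon a^2}{2}+\frac{\epsilon^3}{24d^2}
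+O(\epsilon\lvert a\rvert+\epsilon^2).
\end{align*}
\end{prop}
\begin{proof}
The dual sheaf $\mathcal{E}xt^1(Q,\omega_T)$ is semistable of slope $-a$.
By Serre duality, Lemma~\ref{lem:Clifford} therefore bounds
$\min\{h^0,h^1\}$ for semistable sheaves of either sign of slope. We have
\begin{align*}
h^0=\max\{\chi,0\}+\min\{h^0,h^1\}, \quad
h^1=\max\{-\chi,0\}+\min\{h^0,h^1\}.
\end{align*}
Since $\chi(Q(ik))=\epsilon(a+ik)$, the terms with $\chi$ contribute at
most $\epsilon(\lvert a\rvert+k)^2/2$ to $k\Theta(Q)$. Only $O(\epsilon)$
of the other terms are non-zero, and they contribute at most
\begin{align*}
\int_{\lvert t\rvert\le\epsilon/2d}
\frac{1}{2d}\left(\frac{\epsilon}{2}-d\lvert t\rvert\right)^2\,\mathrm{d}t
+O(\epsilon^2)=\frac{\epsilon^3}{24d^2}+O(\epsilon^2).
\end{align*}
\end{proof}

\subsection{Logarithmic subsheaves}
Let $P$ be a pure subquotient of $E_T$. The sheaf $F^{\ast}P$ has its
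canonical connection. We identify subsheaves of $F^{\ast}P\otimes L$ with
those of $F^{\ast}P$, but we always compute $\chi$ and slopes with the
twist by $L$. A saturated subsheaf $A\subset F^{\ast}P\otimes L$ is
determined by its stalks at the generic points of $\Gamma$. It has an
$\oO_T$-linear second fundamental form
\begin{align*}
\psi_A\colon A\otimes\tT\to(F^{\ast}P\otimes L)/A.
\end{align*}
We define $A^{+}\supset A$ by requiring that $A^{+}/A$ is the saturation
of the image of $\psi_A$. We write $A^{(l)}$ for the $l$-th iterate of
this operation.

\begin{defi}
A saturated subsheaf $A$ is logarithmic if $\psi_A$ vanishes on
$A\otimes\tT_{\log}$.
\end{defi}

Let $\eta$ be a generic point of $\Gamma$, and $R=\oO_{T,\eta}$. We take
\'etale coordinates $(s,u)$ with $\Gamma=\{s=0\}$ near $\eta$. Then
$\tT_{\log}$ is generated at $\eta$ by $s\partial_s$ and $\partial_u$.

\begin{lem}\label{lem:chain}
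A logarithmic subsheaf $A\subset G$ determines saturated subsheaves
\begin{align*}
E_0(A)\subset E_1(A)\subset\cdots\subset E_{p-1}(A)\subset E_T,
\end{align*}
which increase with $A$ and have the following properties.

(i) At each generic point, $A=\sum_js^jF^{\ast}E_j(A)$. The sheaf
$E_{p-1}(A)/E_0(A)$ is an $\oO_{\Gamma}$-module, and
$e(A)=\sum_je(E_j(A))$.

(ii) The sheaf $A^{+}$ is logarithmic, $A^{+}/A$ is an
$\oO_{\Gamma}$-module, and $E_j(A^{+})=E_{\min\{j+1,p-1\}}(A)$.
\end{lem}
\begin{proof}
Let $V$ be the stalk of $E_T$ at $\eta$, regarded as a module over the
subring $R^p$ through $F\colon R\cong R^p$. The stalk of $F^{\ast}E_T$ is
\begin{align*}
R\otimes_{R^p}V=\bigoplus_{0\le i,j<p}u^is^jV.
\end{align*}
The summands are the joint eigenspaces of $u\partial_u$ and
$s\partial_s$. Hence $A_{\eta}=\bigoplus u^is^jV_{ij}$ for submodules
$V_{ij}\subset V$. Stability under $\partial_u$ and under multiplication
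by $u$ shows that $V_{ij}=V_j$ is independent of $i$. Multiplication by
$s$ gives $V_j\subset V_{j+1}$ and $s^pV_{p-1}\subset V_0$. Note that
$s^p\in R^p$ acts on $V$ as $s$ acts on $E_T$.

We let $E_j(A)$ be the saturated subsheaf with generic stalks $V_j$.
This gives (i), where the last formula holds because the residue field of
$R$ has degree $p$ over that of $R^p$. Finally
$A^{+}_{\eta}=A_{\eta}+\partial_sA_{\eta}$, and $\partial_s$ maps
$u^is^jV_j$ onto $u^is^{j-1}V_j$ for $0<j<p$. This gives (ii).
\end{proof}

The conormal slope enters through the following observation.

\begin{lem}\label{lem:drop}
Let $A'\subset A$ be saturated subsheaves of $F^{\ast}P\otimes L$. Suppose
that $A$ is logarithmic, that $(A')^{+}\subset A$, and that $A/A'$ is an
$\oO_{\Gamma}$-module. Then there is a generically surjective map
\begin{align*}
(A/A')\otimes\nN\to A^{+}/A.
\end{align*}
In particular $\mu_{\min}(A^{+}/A)\ge\mu_{\min}(A/A')-\lambda$.
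\end{lem}
\begin{proof}
By the assumptions, $\psi_A$ factors through
$(A/A')\otimes(\tT/\tT_{\log})$. We restrict it to $\nN$. By
Lemma~\ref{lem:N}, tensoring with $\nN$ lowers the slope of any pure
$\oO_{\Gamma}$-module by at most $\lambda$.
\end{proof}

\begin{prop}\label{prop:average}
Let $A\subset G$ be logarithmic, and set $e_j=e(E_j(A))$. Then
\begin{align*}
\chi(A)\le\frac{\lambda}{2}\sum_{j=1}^{p-1}j(p-j)(e_j-e_{j-1})+O(p),
\end{align*}
with an implied constant independent of $A$.
\end{prop}
\begin{proof}
First let $P$ be a pure subquotient of $E_T$ which is an
$\oO_{\Gamma}$-module. For $0\le i\le p$, let
$P^i\subset F^{\ast}P\otimes L$ be the saturated subsheaf with generic
stalks $s^iF^{\ast}P$. It is logarithmic. We have $P^p=0$, and
$(P^i)^{+}=P^{i-1}$ for $0<i<p$. The quotients $P^i/P^{i+1}$ are
$\oO_{\Gamma}$-modules with the same generic ranks as $P$. So the maps
\begin{align*}
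(P^i/P^{i+1})\otimes\nN\to P^{i-1}/P^i
\end{align*}
of Lemma~\ref{lem:drop} are generically bijective. Hence the sequence
\begin{align*}
\chi(P^i/P^{i+1})-i\lambda e(P), \quad 0\le i<p,
\end{align*}
is non-increasing. The mean of its last $p-j$ terms is at most the mean
of all the terms, which says that
\begin{align}\label{mean}
\chi(P^j)\le\frac{p-j}{p}\chi(F^{\ast}P\otimes L)
+\frac{\lambda}{2}j(p-j)e(P).
\end{align}

Now write $E_j=E_j(A)$ and $P_j=E_j/E_{j-1}$. We filter $A$ by its
intersections with the sheaves $F^{\ast}E_j\otimes L$. The first piece is
$F^{\ast}E_0\otimes L$. By the description of $A_{\eta}$ in the proof of
Lemma~\ref{lem:chain}, the $j$-th piece is a subsheaf of $(P_j)^j$ of
finite colength. Summing (\ref{mean}) over $j$, we obtain
\begin{align*}
\chi(A)\le\frac{1}{p}\sum_{j=0}^{p-1}\chi(F^{\ast}E_j\otimes L)
+\frac{\lambda}{2}\sum_{j=1}^{p-1}j(p-j)e(P_j).
\end{align*}
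The first term is at most $O(p)$ by (\ref{RR2}).
\end{proof}

\subsection{The Harder-Narasimhan filtration of $G$}
Let $\epsilon_i$ and $a_i$ be the multiplicities and slopes of the
Harder-Narasimhan factors of $G$. Then $\sum\epsilon_i=pe$. There is a
constant $c_3$ such that
\begin{align}\label{range}
\lvert a_i\rvert\le c_3p.
\end{align}
Indeed a fixed twist of $E_T$ is globally generated, which gives the
lower bound. The same argument applied to $\mathcal{E}xt^1(E_T,\oO_T)$,
whose formation commutes with $F^{\ast}$, gives the upper bound.

For $t\in\mathbb{R}$, let $G_t\subset G$ be the step of the filtration
formed by the factors of slope at least $t$. It contains every subsheaf
with $\mu_{\min}\ge t$. Let $A_t$ be the smallest logarithmic subsheaf
containing $G_t$. The next lemma rests on the argument of
G\'erard-Levelt~\cite{GL} for regular singular connections.

\begin{lem}\label{lem:closure}
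We have $\mu_{\min}(A_t)\ge t-eK$. For all $l\ge 1$, we have
\begin{align*}
A_t^{(l)}\subset G_{t-(e+1)K-l\lambda}.
\end{align*}
\end{lem}
\begin{proof}
Set $B_0=G_t$, and let $B_{i+1}/B_i$ be the saturation of the image of
$B_i\otimes\tT_{\log}$ under $\psi_{B_i}$. The union of the $B_i$ is
$A_t$. Since $\tT_{\log}(K)$ is globally generated, we have
$\mu_{\min}(B_i)\ge t-iK$. So for the first claim it is enough to show
$B_e=A_t$.

We work at a generic point $\eta$. The $R$-module $G_{\eta}$ is generated
by $e$ elements. As $R$ is a discrete valuation ring, so is $A_{t,\eta}$.
Hence $U=A_{t,\eta}/sA_{t,\eta}$ has dimension at most $e$ over the residue
field. The operators $s\partial_s$ and $\partial_u$ act on $U$. The
images $U_i\subset U$ of $B_{i,\eta}$ satisfy
\begin{align*}
U_{i+1}=U_i+s\partial_sU_i+\partial_uU_i.
\end{align*}
So they increase strictly until they reach $U$, and $U_e=U$. Nakayama's
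lemma gives $B_{e,\eta}=A_{t,\eta}$.

Since $\tT(K)$ is globally generated, we get
$\mu_{\min}(A_t^{+}/A_t)\ge t-(e+1)K$. By Lemma~\ref{lem:chain} (ii) and
Lemma~\ref{lem:drop}, the number $\mu_{\min}(A_t^{(i+1)}/A_t^{(i)})$ drops
by at most $\lambda$ when $i$ increases by one. The second claim follows.
\end{proof}

We can now bound the variance of the slopes. The bound improves when one
of the factors is large, and this is needed for the sharp constant.

\begin{prop}\label{prop:variance}
Define $x\in[0,1]$ by $\max_i\epsilon_i=(1-x)pe$. Then
\begin{align*}
\sum_i\epsilon_ia_i^2\le\frac{3x-x^3}{24}\lambda^2ep^3+O(p^{5/2}).
\end{align*}
\end{prop}
\begin{proof}
Let $l=\lfloor\sqrt{p}\rfloor$ and $\omega=(e+1)K+l\lambda$. For
$0\le j<p$, the function $e_j(t)=e(E_j(A_t))$ decreases from $e$ to $0$.
By Lemma~\ref{lem:chain} (ii) and Lemma~\ref{lem:closure},
\begin{align}\label{transv}
e_{j+l}(t)\le e_j(t-\omega)\quad\text{if }j+l<p.
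\end{align}
Let $a$ be the slope of a factor of maximal multiplicity, and set
$a'=a+eK+1$ and
\begin{align*}
z_j=e-e_j(a)+e_j(a')\in[0,e].
\end{align*}
We have $G_a\subset A_a$ and $A_{a'}\subset G_{a+1}$. So
Lemma~\ref{lem:chain} (i) gives
\begin{align}\label{z}
\sum_jz_j=pe-e(A_a)+e(A_{a'})\le xpe.
\end{align}

Let $I=[-c_3p,c_3p]\setminus[a,a'+\omega]$. The integral of the
non-negative function $e_j(t-\omega)-e_j(t)$ over $\mathbb{R}$ is
$\omega e$. Its integral over $[a,a'+\omega]$ is at least
$\omega(e_j(a)-e_j(a'))$. Hence, by (\ref{transv}), the numbers
$W_j=\int_Ie_j(t)\,\mathrm{d}t$ satisfy
\begin{align}\label{W}
W_{j+l}-W_j\le\omega z_j\quad\text{if }j+l<p.
\end{align}
They are non-decreasing in $j$, and they are $O(p)$.

By (\ref{range}) and $\chi(G)=O(p)$, we have
\begin{align*}
\sum_i\epsilon_ia_i^2=\int_{-c_3p}^{c_3p}\chi(G_t)\,\mathrm{d}t+O(p^2)
=\int_I\chi(G_t)\,\mathrm{d}t+O(lp^2).
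\end{align*}
For $t\in I$, Lemma~\ref{lem:closure} gives $A_t\subset G_{t-eK}$ and
\begin{align*}
\chi(G_t)\le\chi(A_t)+(c_3p+eK)\,e(G_{t-eK}/G_t).
\end{align*}
The integral of $e(G_{t-eK}/G_t)$ over $\mathbb{R}$ is $e^2Kp$. So
Proposition~\ref{prop:average} yields
\begin{align*}
\sum_i\epsilon_ia_i^2\le
\frac{\lambda}{2}\sum_{j=1}^{p-1}j(p-j)(W_j-W_{j-1})+O(lp^2).
\end{align*}
The weight $j(p-j)$ varies by $O(lp)$ on an interval of length $l$, and
it is $O(lp)$ within distance $l$ of $0$ or $p$. Therefore
\begin{align*}
\sum_i\epsilon_ia_i^2
&\le\frac{\lambda}{2l}\sum_{j=0}^{p-1-l}j(p-j)(W_{j+l}-W_j)+O(lp^2)\\
&\le\frac{\lambda\omega}{2l}\sum_{j=0}^{p-1}j(p-j)z_j+O(lp^2),
\end{align*}
by (\ref{W}). Under the constraints $0\le z_j\le e$ and (\ref{z}), the
last sum is largest when the $z_j$ are concentrated around $j=p/2$. So it
is at most
\begin{align*}
ep^3\int_{(1-x)/2}^{(1+x)/2}t(1-t)\,\mathrm{d}t+O(p^2)
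=\frac{3x-x^3}{12}ep^3+O(p^2).
\end{align*}
Since $\omega/l=\lambda+O(1/l)$, the proposition follows.
\end{proof}

\subsection{Conclusion of the proof}
We have $\sum\epsilon_i^3\le(1-x)^2e^3p^3$ and $e/d=M/H^3\le\lambda$.
We apply Proposition~\ref{prop:Theta} to each Harder-Narasimhan factor of
$G$. By (\ref{range}), the error terms add up to $O(p^2)$. Together with
Proposition~\ref{prop:variance}, this gives
\begin{align*}
k\Theta(G)&\le\frac{\lambda^2ep^3}{24}
\left(\frac{3x-x^3}{2}+(1-x)^2\right)+O(p^{5/2})\\
&=\frac{\lambda^2ep^3}{24}\left(1-\frac{x(1-x)^2}{2}\right)+O(p^{5/2}).
\end{align*}
By (\ref{RR3}), (\ref{Theta}) and $e=kM$, we conclude that
\begin{align*}
\ch_3^B(E)\le\frac{\lambda^2M}{24}+O(p^{-1/2}).
\end{align*}
Letting $p\to\infty$ proves (\ref{goal}), and hence
Theorem~\ref{thm:BG}. \qed

\section{Proof of Theorem~\ref{thm:DM}}\label{sec:DM}

In this section $X$ is a Calabi-Yau 3-fold and $\kappa=H^3$. We fix $v$
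as in (\ref{v}), and set $N=N(v)$ and $b=-(\beta\cdot H)/m\kappa$. Then
\begin{align}\label{twistv}
M_b(v)=m\kappa, \quad H\cdot\ch_2^{bH}(v)=0, \quad
\ch_3^{bH}(v)=\frac{\kappa}{24}m^3-N.
\end{align}

\subsection{The vanishing statement}
If $\DT_H(v)\neq 0$, there is a slope semistable sheaf $E$ of class $v$.
Under the assumptions of Theorem~\ref{thm:DM} (i), we have
$\lambda(E)\le m$. So Theorem~\ref{thm:BG} and (\ref{twistv}) give
$N\ge 0$, as required.

For Corollary~\ref{cor:polar}, we take $H=D$. Lemma~\ref{lem:conormal}
gives $\lambda(E)\le 1$, and Theorem~\ref{thm:BG} applies with $M=D^3$.

\begin{rmk}\label{rmk:small}
Suppose that $S^{\nu}\to X$ is unramified in codimension one. Then
$c_1(N_S^{\vee})=-K_{S^{\nu}}$, so $\lambda(S)\le 1$ as soon as
$(K_{S^{\nu}}+H)\cdot H\ge 0$. Hence, for any $m\ge 1$, the support of a
semistable sheaf with $N<0$ must have a component $S$ of one of two
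kinds. Either $S^{\nu}\to X$ is ramified along a curve, or
$(K_{S^{\nu}}+H)\cdot H<0$.
\end{rmk}

\subsection{Numerical classes}
We turn to Theorem~\ref{thm:DM} (ii). We choose a constant $c\ge 1$,
depending only on $(X,H)$, with the following two properties.
\begin{itemize}
\item If $I_{n',\beta'}\neq 0$ or $P_{n',\beta'}\neq 0$, then
$n'\ge-c(\beta'\cdot H)^2$.
\item If $\beta'$ is effective and $\Lambda$ is a real divisor class with
$H^2\cdot\Lambda=0$, then
$\lvert\Lambda\cdot\beta'\rvert\le c\,(\beta'\cdot H)\sqrt{-H\cdot\Lambda^2}$.
\end{itemize}
The first is the classical quadratic bound for the arithmetic genus of a
projective curve. The second follows from the Hodge index theorem and
Kleiman's criterion. With $C$ as in Theorem~\ref{thm:LLPZ}, we set
\begin{align*}
\mu_0=\min\left\{\frac{1}{300c\kappa},\ \frac{1}{C+1}\right\}.
\end{align*}
From now on we assume that
\begin{align*}
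0<\mu\le\mu_0, \quad \delta=\frac{\mu\kappa}{2}, \quad
m>\frac{100}{\mu^2}, \quad
N<\frac{\mu\kappa}{24}m^{3-\xi}\le\frac{\mu\kappa}{24}m^2.
\end{align*}

Given a splitting (\ref{v12}) of $v$, we set $d_i=\beta_i\cdot H\ge 0$ and
write
\begin{align*}
\frac{D_1+D_2}{2}-bH=\tau H+\Lambda, \quad H^2\cdot\Lambda=0.
\end{align*}
We define its \textit{weight} to be
\begin{align*}
w=d_1+d_2-H\cdot\Lambda^2\ge 0.
\end{align*}
The class of $D_2-D_1$ is $mH$. Comparing $v_1+v_2$ with (\ref{twistv}),
we find $\tau=(d_2-d_1)/m\kappa$ and
\begin{align}\label{depth}
N=\frac{mw}{2}+n_1+n_2+\frac{(d_2-d_1)^2}{2m\kappa}
+\Lambda\cdot(\beta_2-\beta_1).
\end{align}
We also have
\begin{align}\label{Mi}
M_b(v_i)=\kappa\left(\frac{m}{2}+(-1)^i\tau\right), \quad
\Delta(v_i)=\kappa(2d_i-H\cdot\Lambda^2).
\end{align}
The numerators of $\nu_{\alpha,b}(v_1)$ and $\nu_{\alpha,b}(v_2)$ vanish
exactly when
\begin{align}\label{alpha}
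\alpha^2=\frac{m^2}{4}+\tau^2-\frac{w}{\kappa}.
\end{align}

\begin{lem}\label{lem:small}
For a splitting of $v$, the following are equivalent.

(a) $w\le m/32c$.

(b) The inequalities (\ref{cutoff}) hold.

(c) $M_b(v_i)>0$ and $\nu_{\alpha,b}(v_i)=0$ for $i=1,2$, for some
$\alpha>m/2-\mu$.
\end{lem}
\begin{proof}
Assume (a). Then $n_i\ge-cw^2\ge-mw/32$. Also
\begin{align*}
\lvert\Lambda\cdot(\beta_2-\beta_1)\rvert\le cw^{3/2}\le\frac{mw}{8},
\end{align*}
since $m\ge 2c$. By (\ref{depth}) we get $n_1+n_2\le N-3mw/8$. Therefore
\begin{align*}
w\le\frac{4N}{m}<\frac{\mu\kappa}{6}m^{2-\xi}, \quad
\lvert n_i\rvert\le N.
\end{align*}
This implies (b). It also gives $\lvert\tau\rvert<\mu/6$, and it shows
that the right side of (\ref{alpha}) is bigger than
$m^2/4-\mu m/6>(m/2-\mu)^2$. So (c) holds.

Assume (b). Then $d_i<\delta m$, $n_i>-\delta m^2$ and $N<\delta m^2$.
So (\ref{depth}) gives
\begin{align*}
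w\le 6\delta m+4c\delta\sqrt{w}\le 6\delta m+\sqrt{w}.
\end{align*}
Since $\delta m\ge 4$, it follows that $w\le 12\delta m\le m/50c$. So (a)
holds.

Assume (c). Since $\Delta(v_i)\ge 0$, we have $M_b(v_i)\ge\alpha\kappa$
for both $i$, and hence $M_b(v_i)\le(m-\alpha)\kappa$. Thus
\begin{align*}
\Delta(v_i)\le\kappa^2\left((m-\alpha)^2-\alpha^2\right)<2\mu\kappa^2m.
\end{align*}
By (\ref{Mi}) we get $w<2\mu\kappa m\le m/150c$. So (a) holds.
\end{proof}

\subsection{Wall and chamber structure}

\begin{lem}\label{lem:walls}
(i) There is no $\nu_{\alpha,b}$-semistable object of class $v$ for
$\alpha\le m/2-\mu$.

(ii) For $\alpha>m/2-\mu$, every decomposition of $v$ at $(\alpha,b)$ has
the form $v=v_1+v_2$, with $v_1$ of rank $-1$ and $v_2$ of rank $1$.

(iii) Let $v=v_1+v_2$ be a decomposition as in (ii), or a splitting as
in Lemma~\ref{lem:small} (c). Then the $\nu_{\alpha,b}$-semistable objects
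of class $v_i$ are those listed at the end of
Subsection~\ref{subsec:tilt}.
\end{lem}
\begin{proof}
(i) For such an object, Theorem~\ref{thm:LLPZ} and (\ref{twistv}) give
\begin{align*}
N\ge\frac{m\kappa}{6}(\mu m-\mu^2)-Cm\kappa>\frac{\mu\kappa}{24}m^2,
\end{align*}
since $\mu m>100(C+1)$. This contradicts our assumption on $N$.

(ii) Suppose first that some summand has non-zero rank. Then there are
summands of positive and of negative rank. The values of $M_b$ add up to
\begin{align*}
m\kappa<2\alpha\kappa+2\mu\kappa<2\alpha\kappa+1.
\end{align*}
By (\ref{mass}), there are exactly two summands, of ranks $-1$ and $1$.

Suppose next that all the summands have rank zero. Their values
$M_j$ of $M_b$ are integers with $1\le M_j\le m\kappa-1<2\alpha\kappa$.
By (\ref{mass}), these classes have no wall at or above $\alpha$. So they
are classes of slope semistable sheaves. By Theorem~\ref{thm:BG} and
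$\lambda\le 12$, the $j$-th summand has
$\ch_3^{bH}\le M_j^3/24\kappa^2+6M_j$. Since
$\sum M_j^3\le(m\kappa-1)^3+1$, we obtain
\begin{align*}
N\ge\frac{m(m-1)}{8}-6m\kappa>\frac{m^2}{24}.
\end{align*}
This is again a contradiction.

(iii) In both cases $M_b(v_i)\le(m-\alpha)\kappa<\alpha\kappa+1$. We move
a point $(\alpha',b')$ upwards from $(\alpha,b)$ along the curve on which
$v_i$ has tilt slope zero. The quantity
\begin{align*}
M_{b'}(v_i)-\alpha'\kappa
=\sqrt{\Delta(v_i)+(\alpha'\kappa)^2}-\alpha'\kappa
\end{align*}
does not increase, so it stays below $1$. By (\ref{mass}), the class
$v_i$ has no decomposition at any of these points. Hence it has no wall
there.
\end{proof}

\subsection{The formula for DT invariants}
By (\ref{mass}) and Lemma~\ref{lem:walls} (ii), the class $v$ has no
decomposition for $\alpha>m/2$. So every slope semistable sheaf of class
$v$ is slope stable, hence Gieseker stable, and
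$J_{\alpha,b}(v)=\DT_H(v)$ for $\alpha>m/2$. By Lemma~\ref{lem:walls} (i),
we have $J_{\alpha,b}(v)=0$ at $\alpha=m/2-\mu$, and this point is not a
wall.

By Lemma~\ref{lem:walls} (ii), the formula (\ref{JS}) applies at each of
the finitely many walls in between. We write the classes $v_i$ in it as
in (\ref{v12}). By Lemma~\ref{lem:walls} (iii), the invariant
$J_{\alpha,b}(v_1)$ is the sum of $P_{n_1,\beta_1}$ over the finitely many
$D_1\in\Pic(X)$ in the given rational class. Similarly
$J_{\alpha,b}(v_2)$ is the sum of $I_{n_2,\beta_2}$ over the possible
$D_2$.

Adding up (\ref{JS}), we obtain (\ref{DM}) with the sum taken over the
splittings which satisfy Lemma~\ref{lem:small} (c). By that lemma, these
are exactly the splittings which satisfy (\ref{cutoff}). This proves
Theorem~\ref{thm:DM} (ii). \qed

\section{Appendix}\label{sec:app}

\subsection{Examples of equality}
If $S\in\lvert mH\rvert$ is smooth and $B=-mH/2$, then
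$\ch^B(\oO_S)=(0,mH,0,m^3H^3/24)$ and $\lambda(S)=-m$. So (\ref{BG}) is an
equality, with the first term of the maximum.

Next let $S\cong\mathbb{P}^2$ be a surface in $X$ with normal bundle
$\oO(-r)$ for some $r\ge 1$, and suppose that $H|_S$ is the class of a
line. Then $M=1$ and $\lambda(S)=r$. For $B=rH/2$ we have
$\ch^B(\oO_S)=(0,S,0,r^2/24)$. So (\ref{BG}) is an equality, with the
second term of the maximum. On a Calabi-Yau 3-fold we have $r=3$.

\subsection{The conormal term is necessary for ample supports}
One might expect that $\ch_3^B(E)\le D^3/24$ holds on every 3-fold when
$\ch_1(E)=D$ is ample and $H=D$. This is the analogue of the inequality
behind Conjecture~\ref{conj} (i) for $m=1$. It is false.

\begin{prop}
There are a smooth projective 3-fold $X$, an ample divisor $D$ and a
$D$-slope semistable two dimensional sheaf $E$ such that, for $B=-D/2$,
\begin{align*}
\ch^B(E)=\left(0,D,0,\frac{2975}{24}\right), \quad D^3=1175.
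\end{align*}
\end{prop}
\begin{proof}
Let $\Sigma$ be the Fermat quintic curve. The group
$\mathbb{Z}/5\mathbb{Z}$ acts on it by scaling one coordinate. There are
five fixed points, all with the same tangent character, and the quotient
is $\mathbb{P}^1$. Let $\widetilde{X}$ be the blow-up of $\Sigma^3$ at the
$125$ fixed points of the diagonal action, with exceptional divisor
$\widetilde{P}$. The fixed locus on $\widetilde{X}$ is $\widetilde{P}$, so
the quotient $\rho\colon\widetilde{X}\to X$ has smooth target.

The image of $\widetilde{P}$ consists of $125$ planes $P_i$ with normal
bundle $\oO(-5)$, so $P_i^3=25$. Let $S_1,\ldots,S_{15}\subset X$ be the
images of the strict transforms of the fibers of the three projections
$\Sigma^3\to\Sigma$ over the fixed points. Each of these fibers contains
$25$ of the blown-up points, so $S_j^3=-5$. We set
\begin{align*}
D=2\sum_jS_j+\sum_iP_i.
\end{align*}
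Let $f_1,f_2,f_3$ be the pull-backs to $\widetilde{X}$ of the fiber
classes, and $f=f_1+f_2+f_3$. Then $\rho^{\ast}D\equiv 10f-\widetilde{P}$,
and $D^3=(6000-125)/5=1175$.

The three classes $5f_i-\widetilde{P}$ are represented by effective
divisors without a common point. Hence $5f-\widetilde{P}$ is nef. Since
$f$ is the pull-back of an ample class and $-\widetilde{P}$ is relatively
ample over $\Sigma^3$, the class $10f-\widetilde{P}$ is ample. So $D$ is
ample.

Let $A$ be the pull-back of $\oO(1,1,1)$ under $X\to(\mathbb{P}^1)^3$, so
that $\rho^{\ast}A\equiv 5f$. The class $S_j-D+2A$ is numerically trivial
on $S_j$, and $D|_{P_i}$ is the class of a line. By
Grothendieck-Riemann-Roch,
\begin{align*}
\ch^B(\oO_{S_j}(-A))=\left(0,S_j,0,-\frac{5}{24}\right), \quad
\ch^B(\oO_{P_i}(-3))=\left(0,P_i,0,\frac{25}{24}\right).
\end{align*}
All these sheaves are slope stable with the same slope. So
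\begin{align*}
E=\bigoplus_j\oO_{S_j}(-A)^{\oplus 2}\oplus\bigoplus_i\oO_{P_i}(-3)
\end{align*}
is slope semistable, and $24\ch_3^B(E)=125\cdot 25-30\cdot 5=2975$.
\end{proof}

This 3-fold is not Calabi-Yau, so it is not a counterexample to
Conjecture~\ref{conj} (i). It shows that a proof of the bound $N(v)\ge 0$
for semistable sheaves with $m=1$ would have to use more about $X$ than
its smoothness.

\end{document}
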